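\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\qed}{\hspace*{\fill}$\blacksquare$\medskip}
\newcommand{\noi}{\noindent}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\dc}{\delta_{\rm c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\vt}{\vartheta}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\one}{{\bf 1}}
\newcommand{\uz}{{\underline 0}}
\newcommand{\uo}{{\underline 1}}
\newcommand{\sG}{{\sf G}}
\newcommand{\sM}{{\sf M}}
\newcommand{\sI}{{\sf I}}
\newcommand{\sB}{{\sf B}}
\newcommand{\np}{\nu_\perp}
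\newcommand{\nl}{\nu_\parallel}

\begin{document}

\title{Critical exponents of contact processes\\ on the hierarchical group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noi
We determine the critical behavior of the contact process on the hierarchical
group of any fixed freedom, in all sufficiently low effective dimensions. The
survival probability, the susceptibility, the correlation length and time, and
the critical survival tail and mean population all obey power laws, up to
constant factors. The exponents are not those of mean-field theory. They
satisfy the scaling and hyperscaling relations predicted for directed
percolation, and they do not change when the infection rates are perturbed. The
correlation functions of the density in a critical block have a universal
scaling limit. The proof rests on an exact renormalization transformation with
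a nontrivial fixed point. The transformation keeps all modes of a block, and
the Schwarz lemma shows that the fast modes are irrelevant.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

\subsection{Main result}

Fix $N\geq 2$. The {\em hierarchical group} $\Omega_N$ consists of the
sequences $i=(i_0,i_1,\ldots)$ in $\Z/N\Z$ that vanish from some point on. Write
$|i|$ for the least $k\geq0$ with $i_k=i_{k+1}=\cdots=0$. Let $(\al_k)_{k\geq1}$
be positive and summable, and let $\de>0$. In the {\em contact process}
$(X_t)_{t\geq0}$, a set $X_t\subset\Omega_N$ of infected sites evolves as
follows: each $i\in X_t$ recovers at rate $\de$, and passes the infection to
$j\neq i$ at rate
\begin{equation}
a(i,j):=\al_{|i-j|}N^{-|i-j|}.
\end{equation}
We start from $X_0=\{0\}$ and study
\begin{equation}
\theta_\de(t):=\P[X_t\neq\emptyset],\quad
\tau_\de(t):=\E|X_t|,\quad
\chi(\de):=\int_0^\infty\!\tau_\de(t)\,dt,\quad
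r(\de):=\lim_{t\to\infty}\frac{\log\tau_\de(t)}t.
\end{equation}
The last limit exists by submultiplicativity \cite{Swa09}. The {\em critical
recovery rate} is $\dc:=\sup\{\de:\theta_\de(\infty)>0\}$.

Our assumption on the rates is that for some $d>0$, with $q:=N^{-2/d}$,
\begin{equation}\label{assum}
u_n:=\log\frac{q\,\al_{n+1}}{\al_{n+2}}\quad\mbox{satisfies}\quad
\sup_{n\geq0}|u_n|\leq1\quad\mbox{and}\quad\sum_{n\geq0}|u_n|<\infty.
\end{equation}
The basic example is $\al_k=q^k$. In that case the random walk with jump rates
$a(i,j)$ has return probabilities of order $t^{-d/2}$ \cite[Section~1.2]{AS10}.
One therefore calls $d$ the {\em effective dimension}, and assigns the linear
size $L_n:=N^{n/d}$ to the block $\Omega^n:=\{i:|i|\leq n\}$ of $N^n$ sites.

Let $X^{(n)}$ be the process in which infections leaving $\Omega^n$ are
suppressed, and let $\tau_n$ and $\chi_n$ be the corresponding versions of
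$\tau_\de$ and $\chi$. Define the {\em lifetime} $T_n$ of a block, and for
$\chi(\de)<\infty$ the {\em correlation length} $\xi(\de)$, by
\begin{equation}
\P[X^{(n)}_t\neq\emptyset]=e^{-t/T_n+o(t)},\qquad
\xi(\de):=\min\{L_n:\chi_n(\de)\geq\tfrac12\chi(\de)\}.
\end{equation}
We write $f\asymp g$ if $f/g$ stays between two positive constants, which may
depend on $N$ and on the infection rates.

\begin{theorem}{\bf(Critical exponents)}\label{T:main}
For each $N\geq2$ there is a $d_0(N)>0$ with the following property. For
$0<d\leq d_0(N)$ there exist positive numbers $\beta,\gamma,\np,\nl$, depending
only on $N$ and $d$, such that for all rates satisfying (\ref{assum}) one has
$0<\dc<\infty$ and:\medskip

\noi{\bf(a)} As $\de\uparrow\dc$,
\[
\theta_\de(\infty)\asymp(\dc-\de)^\beta.
\]
{\bf(b)} As $\de\downarrow\dc$,
\[
\chi(\de)\asymp(\de-\dc)^{-\gamma},\qquad
\xi(\de)\asymp(\de-\dc)^{-\np},\qquad
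-r(\de)\asymp(\de-\dc)^{\nl}.
\]
{\bf(c)} At $\de=\dc$, as $t\to\infty$ and $n\to\infty$,
\[
\theta_{\dc}(t)\asymp t^{-\beta/\nl},\qquad
\tau_{\dc}(t)\asymp t^{(d\np-2\beta)/\nl},\qquad
T_n\asymp L_n^{\nl/\np}.
\]
{\bf(d)} The exponents satisfy
\begin{equation}\label{rel}
\gamma=\nl+d\np-2\beta\qquad\mbox{and}\qquad\gamma=2\np.
\end{equation}
Moreover, as $d\to0$ with $N$ fixed,
\begin{equation}\label{expan}
\beta=\frac{\big((N-1)!\,q\big)^{1/(N-1)}}{(N-1)\log N}
\big(1+O(q^{1/(8N)})\big),\qquad d\np=1+O(q^{1/(8N)}).
\end{equation}
\end{theorem}
By (\ref{rel}) and (\ref{expan}), the exponents are far from the mean-field
values $\beta=\gamma=\nl=1$ and $\np=\frac12$. Universality extends beyond the
exponents. Up to the choice of units for density and time, large critical
blocks have the same correlation functions for all rates satisfying
(\ref{assum}).

\begin{theorem}{\bf(Scaling limit)}\label{T:lim}
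Let $d\leq d_0(N)$, assume (\ref{assum}), and let $\de=\dc$. There are numbers
$m_n,\ka_n>0$ such that $m_nL_n^{\beta/\np}$ and $\ka_nL_n^{\nl/\np}$ have
positive finite limits, and such that for all $k\geq1$ and $0<s_1<\cdots<s_k$,
the limit
\begin{equation}\label{Wk}
W_k(s_1,\ldots,s_k):=\lim_{n\to\infty}\frac1{m_n}\,
\E\Big[\prod_{l=1}^k\frac{|X^{(n)}_{s_l/\ka_n}|}{m_nN^n}\Big]
\end{equation}
exists and is finite. The functions $W_k$ depend only on $N$ and $d$, and
$W_k(1,\ldots,k)>0$.
\end{theorem}
Both theorems are perturbative in $d$. The constant $d_0(N)$ produced by the
proof is small, and we do not compute it. We expect the conclusions to hold for
all $d<4$, but we do not prove this.

\subsection{Discussion and outline}

\subsubsection*{Motivation}

Athreya and Swart \cite{AS10} gave conditions under which the hierarchical
contact process has a phase transition. Their theorem gives $\dc>0$ for every
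$d>0$. They present their work as a step towards rigorous renormalization of
interacting particle systems at fixed $N$. Their coupling bounds the process
from below by a contact process on a coarser lattice. It gives up a constant
factor in the infection rates at each step, so it cannot follow the critical
process. In \cite[Section~3.3]{AS10} they ask for an exact transformation. We
construct one, on a class of systems larger than the contact processes, and use
it to describe the transition.

\subsubsection*{Critical exponents}

On $\Z^d$, the critical nearest-neighbor contact process dies out \cite{BG90}.
Mean-field bounds on $\beta$ and $\gamma$ hold on all transitive graphs
\cite{AJ07}. Above the upper critical dimension, the lace expansion gives
mean-field behavior for sufficiently spread-out models \cite{Sak01,HS04}, and
likewise for long-range oriented percolation \cite{CS08}. Hyperscaling
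inequalities are proved in \cite{Sak02}, assuming that the exponents exist. We
have not found in the literature a translation-invariant contact process whose
exponents at the survival threshold are proved to exist and to differ from the
mean-field ones.

The first identity in (\ref{rel}) is the hyperscaling relation of directed
percolation. The second is the hierarchical form of an exact relation predicted
for long-range spreading by Janssen, Oerding, van Wijland and Hilhorst
\cite{JOWH99}; see also \cite{HH99}.

\subsubsection*{Renormalization}

The closest equilibrium analogue of our results is due to Bleher and Sinai
\cite{BS75}. They constructed a non-Gaussian fixed point for Dyson's
hierarchical model, perturbatively near its upper critical dimension. For
percolation on the hierarchical group, Hutchcroft \cite{Hut21,Hut22} computed
the two-point and volume exponents at criticality, without a smallness
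assumption and without constructing a fixed point. For percolation on diamond
lattices and their relatives, renormalization is a map of one real variable, and
exponents and scaling relations are derived in \cite{ABMT26}.

Here time is not hierarchical, and the object to be renormalized is a Markov
process whose state space grows with the scale. In low dimensions a critical
block has two slow modes, one empty and one metastable. Projecting onto two such
modes is a familiar approximation in physics \cite{HV01,Mon15}, and the leading
eigenfunction of a block is also the basis of the coupling in \cite{AS10}. To
obtain exact exponents one cannot discard the other modes. We keep them all, as
is done for tensor networks in \cite{KR22}, and separate them from the slow ones
by a Schur complement, in the spirit of \cite{BFS98}.

The difficulty is then to prove convergence, since the systems at different
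scales live on different spaces. At each step we multiply the deviation of the
slow modes from those of a single site by a complex number $z$. The value $z=1$
gives the true transformation, while $z=0$ erases all earlier steps. Our a
priori bounds hold for $|z|\leq8$, so by the Schwarz lemma the influence of a
step that lies $j$ scales back is of order $8^{-j}$. Decoupling parameters of
this kind are borrowed from cluster expansions \cite{GJ87}. The problem reduces
to a recursion for two real variables with a weak, exponentially decaying
memory.

\subsubsection*{Outline}

Section~\ref{S:step} constructs one renormalization step.
Section~\ref{S:flow} identifies the iterates with blocks of the contact process
and analyzes the fixed point. Section~\ref{S:crit} passes from blocks to the
infinite lattice and proves both theorems. We use only standard facts about the
contact process: the graphical representation, monotonicity, self-duality for
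symmetric rates, and the Harris inequality \cite{Lig99}.

\section{A renormalization transformation}\label{S:step}

\subsection{Some general notation}

Set
\begin{equation}
\eta:=q^{1/(8N)}.
\end{equation}
Constants written as $C$ or implied by $O(\cdot)$ depend only on $N$. Constants
written as $C'$ may depend on the infection rates as well. We assume throughout
that $q$ is smaller than a constant depending only on $N$; this defines
$d_0(N)$.

For a finite set $S$, the standard basis of $\C^S$ is $(e_j)$ and the dual
basis is $(e_j^*)$. Matrices act on column vectors. By $\|\cdot\|$ we denote the
$\ell^1$-norm and its operator norm. For a square matrix $D$ and
$0\leq\vt\leq1$, put
\begin{equation}
\ell^\vt_j(D):=\max_{|\varphi|\leq\vt}{\rm Re}\,(e^{{\rm i}\varphi}D_{jj})
+\sum_{i\neq j}|D_{ij}|.
\end{equation}
This quantity is subadditive in $D$ and is at most $\|De_j\|$. It does not
increase when we pass to a principal submatrix.

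\begin{lemma}{\bf(Dissipative matrices)}\label{L:diss}
Assume $\ell^\vt_j(D)\leq-cw_j^2$ for all $j$, where $c>0$ and $w_j\geq1$. Then
the eigenvalues of $D$ have real part at most $-c$, and
\begin{equation}\label{res}
c\sum_jw_j^2|v_j|\leq\|Dv\|.
\end{equation}
If also $c\geq1$ and $\vt\geq\frac12$, then, with $\|v\|_w:=\sum_jw_j|v_j|$,
\begin{equation}\label{smooth}
\|e^{sD}v\|_w\leq C(cs)^{-1/2}e^{-s/2}\|v\|\qquad(s>0).
\end{equation}
\end{lemma}
{\bf Proof} We have $\|Dv\|\geq\sum_j\big(|D_{jj}|-\sum_{i\neq
j}|D_{ij}|\big)|v_j|$, which gives (\ref{res}). For $|\varphi|\leq\vt$ we have
$\|1+te^{{\rm i}\varphi}D\|\leq1-ct+o(t)$ as $t\downarrow0$. Hence
$\|\exp(se^{{\rm i}\varphi}D)\|\leq e^{-cs}$, which locates the spectrum. If
$\vt\geq\frac12$, Cauchy's formula on the disc of radius $s\sin\frac12$ around
$s$ gives $\|De^{sD}\|\leq C/s$. By (\ref{res}) and Cauchy--Schwarz,
$\|e^{sD}v\|_w^2\leq c^{-1}\|e^{sD}v\|\,\|De^{sD}v\|$, and (\ref{smooth})
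follows.\qed

\subsection{Cells}

A cell is an abstract version of a block. It consists of a finite set
$S=\{0,1\}\cup F$ and three complex matrices $G,M,I$ indexed by $S$. They stand
for the forward generator, multiplication by the density, and infection from
outside. We call $0$ and $1$ {\em slow} and the elements of $F$ {\em fast}. The
row vector $\one:=e_0^*+e_1^*$ stands for total mass. We call $U=(S,G,M,I)$ a
{\em cell with rate} $\eps\in\C$ if
\begin{equation}\label{C0}
\begin{gathered}
Ge_0=0,\qquad Ge_1=\eps(e_0-e_1),\qquad G\,\C^F\subset\C^F,\\
Me_0=0,\qquad\one I=0,\qquad M_{11}=1,\qquad I_{00}+I_{11}=-1.
\end{gathered}
\end{equation}
The {\em trivial cell} with rate $\eps$ describes a single site. It has
$F=\emptyset$ and
\begin{equation}
M^\circ e_0=0,\qquad M^\circ e_1=e_1,\qquad
I^\circ e_0=e_1-e_0,\qquad I^\circ e_1=0.
\end{equation}
A cell has {\em size} $\si>0$ and {\em angle} $\vt\in[0,1]$ if
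\begin{equation}\label{C1}
\|Me_1-e_1\|\leq\eta\si,\qquad\|Ie_1\|\leq\eta\si,\qquad
\|Ie_0-(e_1-e_0)\|\leq\eta,
\end{equation}
and if there are weights $w_j\geq1$ such that for all $j\in F$,
\begin{equation}\label{C2}
\|Me_j\|,\|Ie_j\|\leq w_j,\qquad|M_{0j}|,|I_{0j}|\leq\si w_j,\qquad
\ell_j^\vt(G_{FF})\leq-w_j^2/\eta.
\end{equation}
We set $w_0=w_1:=1$. These conditions persist when $\si$ is increased or $\vt$
is decreased. A trivial cell has every size and angle. Applying (\ref{smooth})
to $G_{FF}$, we see that in a cell with angle $\frac12$,
\begin{equation}\label{semi}
\big\|Me^{sG}v-v_1e^{-\eps s}Me_1\big\|\leq C\eta^{1/2}s^{-1/2}e^{-s/2}\|v\|
\qquad(s>0,\ v\in\C^S).
\end{equation}
Suppose that $\{0,1\}\subset\tilde S\subset S$ and that $\C^{\tilde S}$ is
invariant under $G$, $M$ and $I$. We then call the restriction of $U$ to $\tilde
S$ a {\em subcell}. It inherits the rate, size and angle of $U$.

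We couple $N$ copies of a cell by defining, on $(\C^S)^{\otimes N}=\C^{S^N}$,
\begin{equation}\label{bar}
\bar G:=\sum_kG^{(k)}+\sum_{k\neq l}I^{(k)}M^{(l)},\qquad
\bar M:=\frac1N\sum_kM^{(k)},\qquad\bar I:=\frac1N\sum_kI^{(k)}.
\end{equation}
The superscript indicates the factor on which a matrix acts. Write
$\bar\one:=\one^{\otimes N}$, $\uz:=(0,\ldots,0)$, $\uo:=(1,\ldots,1)$ and
$T:=S^N\setminus\{\uz,\uo\}$. By (\ref{C0}),
\begin{equation}\label{cons}
\bar Ge_\uz=\bar Me_\uz=0\qquad\mbox{and}\qquad\bar\one\bar G=\bar\one\bar I=0.
\end{equation}
The next proposition says that, in a suitable basis and after a change of units,
the coupled system is again a cell. Its set of fast indices is $T$.

\begin{proposition}{\bf(One step)}\label{P:step}
Let $U$ be a cell with size $\si\leq\eta^3$, angle $\vt$ and rate $\eps$, where
$|\eps|\leq\si$. One can associate with $U$ a basis
$(e'_j)_{j\in\{0,1\}\cup T}$ of $\C^{S^N}$ and a number $\la$, not depending on
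the choice of $\si$, $\vt$ or the weights, such that the following hold.\medskip

\noi{\bf(i)} One has $e'_0=e_\uz$ and $\bar Ge'_1=\la(e'_0-e'_1)$. The span of
$(e'_j)_{j\in T}$ is invariant under $\bar G$, and the matrix $D'$ of $\bar G$ on
this span has eigenvalues with real part at most $-\frac15$. Moreover,
$\bar\one={e'_0}^*+{e'_1}^*$, and the map from old to new coordinates has norm at
most $C$.\medskip

\noi{\bf(ii)} Let $\mu$ and $-\tilde\mu$ be the traces of the slow $2\times2$
blocks of $\bar M$ and $\bar I$ in the new basis. Then
\begin{equation}\label{lamu}
\la=\frac{N\eps^N}{(N-1)!}+O(\eta\si^N),\qquad
\mu=1-\frac\eps{N-1}+O(\eta\si),\qquad\tilde\mu=1+O(\si).
\end{equation}
{\bf(iii)} Let $\eps',\Theta,z\in\C$ with $|\Theta|\geq\eta^{-12}$,
$|\arg\Theta|\leq\vt$ and $|z|\leq8$. Let $G'$ have rate $\eps'$ and fast block
$\Theta D'$. Let $M'$ and $I'$ be the matrices of $\bar M/\mu$ and $\bar
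I/\tilde\mu$ in the new basis, and replace their slow columns by
\begin{equation}\label{zdef}
(1-z)M^\circ e_j+zM'e_j\quad\mbox{and}\quad(1-z)I^\circ e_j+zI'e_j\qquad(j=0,1).
\end{equation}
The result, denoted by $R(U;\eps',\Theta,z)$, is a cell with size $\eta\si$ and
angle $\vt-|\arg\Theta|$.\medskip

\noi{\bf(iv)} The basis and $\la,\mu,\tilde\mu$ are real if $U$ is real. They
vary continuously (holomorphically) in continuous (holomorphic) families of
cells that satisfy the hypotheses. If $\tilde U$ is a subcell of $U$, then it has
the same $\la,\mu,\tilde\mu$, and $R(\tilde U;\eps',\Theta,z)$ is a subcell of
$R(U;\eps',\Theta,z)$.
\end{proposition}
For $z=1$ and $\eps'=\Theta\la$ we have $G'=\Theta\bar G$, so nothing has been
approximated. For $z=0$, the trivial cell with rate $\eps'$ is a subcell of
$R(U;\eps',\Theta,0)$. The next three subsections prove
Proposition~\ref{P:step}.

\subsection{The coupled system}

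For $j\in S^N$, let $\bar w_j:=\max_kw_{j_k}$ and let $o(j)$ be the number of
coordinates of $j$ that equal $0$. Call $j$ {\em slow} if $j\in\{0,1\}^N$. We use
the norms
\begin{equation}
\|v\|_{(b)}:=\sum_jb^{o(j)}|v_j|\qquad\mbox{with}\quad
b=4\quad\mbox{or}\quad b=\frac1{100N\si}.
\end{equation}
In both cases $b\geq4$ and $b\si\leq1/(100N)$. The first norm is equivalent to
$\|\cdot\|$. The second will show that emptying all $N$ cells costs a factor
$\si^N$. Let $\bar G^\circ$ and $\bar M^\circ$ be given by (\ref{bar}) for the
trivial cell with rate $\eps$. Thus $\bar G^\circ$ describes the contact process
on the complete graph with $N$ vertices, infection rate $1$ and recovery rate
$\eps$.

\begin{lemma}{\bf(Bounds on the coupled system)}\label{L:bd}
For both values of $b$:\medskip

\noi{\bf(a)} $\|(\bar G-\bar G^\circ)e_j\|_{(b)}\leq C\eta\|e_j\|_{(b)}$ for slow
$j$. Moreover, $\|(\bar G-\bar G^\circ)e_\uo\|_{(b)}\leq C\eta b\si$ and
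$\|\bar G^\circ e_\uo\|_{(b)}\leq Cb\si$.\medskip

\noi{\bf(b)} In the basis $(b^{-o(j)}e_j)_{j\in T}$, the matrix $D:=\bar G_{TT}$
satisfies $\ell_j^\vt\leq-\frac14\bar w_j^2$.\medskip

\noi{\bf(c)} For all $j\in S^N$, $|\bar G_{\uz j}|\leq C\si^{N-o(j)}\bar w_j^2$
and $|\bar M_{\uz j}|+|\bar I_{\uz j}|\leq C\si^{N-o(j)}\bar w_j$.
\end{lemma}
{\bf Proof} Write a single cell in the basis in which $e_0$ is replaced by
$e_0/b$. By (\ref{C1}) and (\ref{C2}), the following hold in that basis.
\begin{itemize}
\item The $j$-th columns of $M$ and $I$ have norm at most $3w_j$.
\item The columns of $M-M^\circ$ and $I-I^\circ$ have norm at most $\eta$ for
$j=0$, and at most $\eta b\si$ for $j=1$.
\item The slow columns of $G$ have norm at most $2b\si$, and $G_{FF}$ is
unchanged.
\end{itemize}
Column norms multiply under tensor products, so (a) follows. It also follows
that the $j$-th column of the second sum in $\bar G$ has norm at most
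$C\bar w_j^2$ in the basis $(b^{-o(j)}e_j)$.

If $j$ is not slow, the maximum defining $\bar w_j$ is attained at a fast
coordinate, so $\ell^\vt_j\leq-\bar w_j^2/\eta+C\bar w_j^2$. If $j\in T$ is slow
and has $k$ ones, then $1\leq k\leq N-1$. Each infection in $\bar G^\circ$
lowers $o(j)$ by one, so
\[
\ell_j^\vt\leq-k(N-k)(\cos1-b^{-1})+2Nb\si+C\eta\leq-\tfrac14.
\]
This proves (b). For (c), take $b=1/(100N\si)$ and bound the $\uz$-entry of a
column by the norm of that column. A term $G^{(k)}$ with $j_k$ fast does not
contribute to $\bar G_{\uz j}$, since $G$ preserves $\C^F$.\qed

\subsection{The slow eigenvalue}

For $|\la|\leq\eta$, define
\begin{equation}
\zeta:=-(D+\la)^{-1}\bar G_{T\uo}\in\C^T,\qquad\phi:=e_\uo+\zeta.
\end{equation}
Then $(\bar G+\la)\phi$ vanishes on $T$. Let $\zeta^\circ$ and $\phi^\circ$ be the
same vectors for the trivial cell with $\la=0$. By Lemma~\ref{L:bd} and
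(\ref{res}), $\|\zeta^\circ\|_{(b)}\leq Cb\si$. Since
\[
(D+\la)(\zeta-\zeta^\circ)
=-\big((\bar G-\bar G^\circ)\phi^\circ\big)_T-\la\zeta^\circ,
\]
the same bounds give
\begin{equation}\label{zeta}
\|(\bar G-\bar G^\circ)\phi^\circ\|_{(b)}\leq C\eta b\si,\qquad
\sum_{j\in T}\bar w_j^2\,b^{o(j)}|\zeta_j-\zeta_j^\circ|\leq C\eta b\si.
\end{equation}

Let $\pi_k$ be the sum of the entries of $\phi^\circ$ over the states with $k$
ones, so that $\pi_N=1$ and $\pi_0=0$. Since $\bar G^\circ\phi^\circ$ vanishes on
$T$, the flux
\[
J:=(k+1)\eps\pi_{k+1}-k(N-k)\pi_k
\]
is the same for $k=0,\ldots,N-1$. Taking $k=0$ shows that
$J=\eps\pi_1=(\bar G^\circ\phi^\circ)_\uz$. Solving downwards from $k=N-1$ gives
$\pi_1=N\eps^{N-1}/(N-1)!+O(|J|)$. Hence
\begin{equation}\label{pi}
J=\frac{N\eps^N}{(N-1)!}+O(\si^{N+1}),\quad
\pi_{N-1}=\frac{N\eps}{N-1}+O(\si^2),\quad\pi_k=O(\si^2)\ \ (k\leq N-2).
\end{equation}

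Now write
\[
(\bar G\phi)_\uz=J+\big((\bar G-\bar G^\circ)\phi^\circ\big)_\uz
+\bar G_{\uz T}(\zeta-\zeta^\circ).
\]
By (\ref{zeta}) with $b=1/(100N\si)$ and Lemma~\ref{L:bd}~(c), the last two
terms are $O(\eta\si^N)$. By (\ref{zeta}) with $b=4$, we have
$\bar\one\phi=1+O(\si)$. Therefore the right-hand side of the equation
\begin{equation}\label{laeq}
\la=(\bar G\phi)_\uz\,/\,\bar\one\phi
\end{equation}
is holomorphic in $|\la|\leq\eta$ and equals $N\eps^N/(N-1)!+O(\eta\si^N)$ there.
By Rouch\'e's theorem, (\ref{laeq}) has exactly one root in this disc, and the
root is simple. From now on $\la$ is this root. It satisfies (\ref{lamu}).

Applying $\bar\one$ to $(\bar G+\la)\phi$ gives $\la\,\bar\one\phi$, by
(\ref{cons}). This equals the $\uz$-entry of that vector, by (\ref{laeq}), so its
$\uo$-entry is zero. Consequently
\begin{equation}\label{e1}
e'_0:=e_\uz,\quad e'_1:=\phi/\bar\one\phi\qquad\mbox{satisfy}\qquad
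\bar Ge_1'=\la(e_0'-e_1').
\end{equation}

Next define a row vector $h$ by $h_\uz:=0$, $h_\uo:=1$ and
$h_T:=-\bar G_{\uo T}(D+\la)^{-1}$. Then $h(\bar G+\la)$ vanishes on $T$ and at
$\uz$. By (\ref{e1}) it annihilates $\phi$, so it vanishes at $\uo$ as well.
Thus $h\bar G=-\la h$. By (\ref{cons}) we have
$\bar G_{\uo T}=-\bar G_{\uz T}-\bar\one_TD$, which gives
\[
h_T-\bar\one_T=(\bar G_{\uz T}-\la\bar\one_T)(D+\la)^{-1}.
\]
The $j$-th entry of the first factor is $O(\si\bar w_j^2)$. So (\ref{res})
yields
\begin{equation}\label{hbd}
\max_{j\in T}|h_j-\bar\one_j|\leq C\si.
\end{equation}

\subsection{The new cell}

{\bf Proof of Proposition~\ref{P:step}} We complete (\ref{e1}) to a basis by
\begin{equation}
f_j:=e_j-h_je_\uo-(\bar\one_j-h_j)e_\uz,\qquad
e'_j:=\eta^{-3}4^{-o(j)}f_j\qquad(j\in T).
\end{equation}
The $f_j$ form a basis of the common kernel of $h$ and $\bar\one$, which is
invariant under $\bar G$. The coordinates of a vector of this kernel with
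respect to $(f_j)$ are its entries on $T$. Hence the matrix of $\bar G$ with
respect to $(f_j)$ is $D-\bar G_{T\uo}h_T$. The columns of the second term have
norm $O(\si)$, so Lemma~\ref{L:bd}~(b) with $b=4$ gives
\begin{equation}\label{Dp}
\ell_j^\vt(D')\leq-\tfrac15\bar w_j^2\qquad(j\in T).
\end{equation}
The dual basis is
\[
{e'_1}^*=\frac h{he_1'},\qquad{e'_0}^*=\bar\one-{e'_1}^*,\qquad
{e'_j}^*v=\eta^34^{o(j)}\big(v_j-({e'_1}^*v)(e_1')_j\big)\quad(j\in T).
\]
Here $he_1'=1+O(\si)$. By (\ref{hbd}), for all $v\in\C^{S^N}$,
\begin{equation}\label{dual}
|{e_0'}^*v-v_\uz|\leq C\si\|v\|,\qquad|{e_1'}^*v|\leq C\|v\|,\qquad
\sum_{j\in T}|{e_j'}^*v|\leq C\eta^3\|v\|.
\end{equation}
Together with (\ref{Dp}) and Lemma~\ref{L:diss}, this proves (i).

By (\ref{zeta}), $\sum_j\bar w_j^2|\zeta_j|\leq C\si$. Consider the two vectors
$\bar Me_1'-e_1'$ and $\bar Ie_1'$. By (\ref{C1}) and (\ref{C2}) they have norm
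$O(\si)$. By Lemma~\ref{L:bd}~(c) and since $N\geq2$, their $\uz$-entries are
$O(\si^2)$. Therefore (\ref{dual}) and (\ref{cons}) give
\begin{equation}\label{sq}
{e_0'}^*\bar Me_1'=O(\si^2),\qquad
{e_0'}^*\bar Ie_1'=-{e_1'}^*\bar Ie_1'=O(\si^2).
\end{equation}
Also ${e_0'}^*\bar Ie_0'=I_{00}+O(\si)=-1+O(\si)$, so $\tilde\mu=1+O(\si)$. By
(\ref{sq}), (\ref{C1}), (\ref{zeta}) and (\ref{pi}),
\[
\mu=\bar\one\bar Me_1'+O(\si^2)
=\frac{\bar\one\bar M^\circ\phi^\circ}{\bar\one\phi^\circ}+O(\eta\si)
=1-\frac{\pi_{N-1}}N+O(\eta\si).
\]
This completes the proof of (ii).

For (iii), note that the conditions on $M$ and $I$ in (\ref{C0}) hold for
$z=1$ by construction. They are affine and hold for the trivial cell, so they
hold for all $z$. For $z=1$, it follows from (\ref{dual}), (\ref{sq}) and
$\si\leq\eta^3$ that
\[
\|M'e_1-e_1\|+\|I'e_1\|\leq C\eta^3\si,\qquad\|I'e_0-(e_1-e_0)\|\leq C\eta^3.
\]
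In the last bound we used $I'_{10}=-I'_{00}=1+I'_{11}$. The replacement
(\ref{zdef}) multiplies these norms by $|z|\leq8$, so (\ref{C1}) holds with size
$\eta\si$.

For $j\in T$, the vectors $\bar Mf_j$ and $\bar If_j$ have norm $O(\bar w_j)$. By
Lemma~\ref{L:bd}~(c) and (\ref{hbd}), their $\uz$-entries are $O(\si\bar w_j)$.
So (\ref{dual}) gives
\[
\|M'e_j\|+\|I'e_j\|\leq C\eta^{-3}\bar w_j,\qquad
|M'_{0j}|+|I'_{0j}|\leq C\eta^{-3}\si\bar w_j.
\]
With the weights $w'_j:=\eta^{-5}\bar w_j$, the first two conditions in
(\ref{C2}) hold with size $\eta\si$. The third follows from (\ref{Dp}), since
\[
\ell_j^{\vt-|\arg\Theta|}(\Theta D')\leq-\tfrac15\eta^{-12}\bar w_j^2
\leq-(w_j')^2/\eta.
\]

The first two claims in (iv) hold because $\la$ is the unique root of
(\ref{laeq}) and is simple, while everything else is a rational function of
$\la$ and the entries of $U$. For a subcell, $\C^{\tilde S^N}$ is invariant under
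$\bar G$, $\bar M$ and $\bar I$. Hence $\C^{T\cap\tilde S^N}$ is invariant under
$(D+\la)^{-1}$. It follows that $\zeta$, equation (\ref{laeq}), and the numbers
$h_j$ with $j\in\tilde S^N$ are the same for $\tilde U$ as for $U$. The new basis
for $\tilde U$ is therefore part of the new basis for $U$, which proves the last
claim.\qed

\section{The renormalization flow}\label{S:flow}

\subsection{Blocks as cells}

We regard measures on the set of subsets of $\Omega^n$ as column vectors, and
write $[A]$ for the unit mass at $A$. Let $\sG_n$ be the transpose of the
generator of $X^{(n)}$, and define
\[
\sM_n[A]:=N^{-n}|A|\,[A],\qquad
\sI_n[A]:=N^{-n}\sum_{i\in\Omega^n}\big([A\cup\{i\}]-[A]\big).
\]
The block $\Omega^{n+1}$ consists of $N$ translates of $\Omega^n$ at mutual
distance $n+1$. Therefore
\begin{equation}\label{rec}
\sG_{n+1}=\sum_k\sG_n^{(k)}+\al_{n+1}N^{n-1}\sum_{k\neq l}\sI_n^{(k)}\sM_n^{(l)},
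\end{equation}
while $\sM_{n+1}$ and $\sI_{n+1}$ are the averages of the $\sM_n^{(k)}$ and the
$\sI_n^{(k)}$. The matrix $\sB(A,A'):=1_{\{A\cap A'=\emptyset\}}$ is invertible,
being a tensor power of an invertible $2\times2$ matrix. Self-duality and a
direct computation give, respectively,
\begin{equation}\label{selfdual}
\sB\sG_n=\sG_n^{\top}\sB\qquad\mbox{and}\qquad\sB\sI_n=-\sM_n\sB.
\end{equation}

Given $\de>0$, we define cells $U_n$ with rates $\eps_n$ as follows. Let $U_0$ be
trivial with rate $\eps_0:=N\de/\al_1$. Call level $n$ {\em regular} if
$|\eps_k|\leq\eta^3$ for all $k\leq n$. In that case, let
$\la_n,\mu_n,\tilde\mu_n$ be the numbers that Proposition~\ref{P:step} associates
with $U_n$, and put
\begin{equation}\label{flow}
\Theta_n:=\frac{e^{u_n}}{Nq\,\mu_n\tilde\mu_n},\qquad
\eps_{n+1}:=\Theta_n\la_n,\qquad U_{n+1}:=R(U_n;\eps_{n+1},\Theta_n,1).
\end{equation}
Since $\eta^{-12}\leq q^{-3/4}$, we have $\Theta_n\geq\eta^{-12}$. By induction,
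all these cells are real and have size $\eta^3$ and angle $1$. Set
\begin{equation}\label{mk}
m_n:=\prod_{k<n}\mu_k,\qquad\ka_n:=\al_{n+1}N^{n-1}m_n^2.
\end{equation}

\begin{lemma}{\bf(Exactness)}\label{L:exact}
If $U_n=(S,G,M,I)$ is defined, then there is a basis in which
\[
\sG_n=\ka_nG,\qquad\sM_n=m_nM,\qquad\sI_n=m_nI,\qquad e_0=[\emptyset],
\]
and in which $\one$ is the total mass. If level $n$ is regular, then
$\tilde\mu_n=\mu_n$ and $\Theta_n=\ka_n/\ka_{n+1}$.
\end{lemma}
{\bf Proof} The first claim holds for $n=0$. Assume it at a regular level $n$. By
(\ref{rec}), $\sG_{n+1}=\ka_n\bar G$, $\sM_{n+1}=m_n\bar M$ and
$\sI_{n+1}=m_n\bar I$. Let $\Pi$ be the projection onto the span of $e_0',e_1'$
along the other new basis vectors. By Proposition~\ref{P:step}~(i), neither $0$
nor $-\la_n$ is an eigenvalue of $D'$, so $\Pi$ is a polynomial in $\sG_{n+1}$.
By (\ref{selfdual}), $\sB\Pi\sB^{-1}=\Pi^\top$. Since $\sM_{n+1}$ is diagonal,
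\[
{\rm tr}(\Pi\sI_{n+1})=-{\rm tr}(\Pi^\top\sM_{n+1})=-{\rm tr}(\Pi\sM_{n+1}).
\]
This says that $\tilde\mu_n=\mu_n$. Now (\ref{assum}) and (\ref{mk}) give
$\Theta_n=\ka_n/\ka_{n+1}$, and the first claim follows at level $n+1$.\qed

\subsection{Loss of memory}

By (\ref{lamu}) and (\ref{flow}), to leading order and for $u_n=0$, the rates
obey $\eps_{n+1}=\eps_n^N/((N-1)!\,q)$. This map has the fixed point
\begin{equation}
\bar\eps:=\big((N-1)!\,q\big)^{1/(N-1)}.
\end{equation}
We measure the rate and the time factor on a logarithmic scale by a pair
$p=(x,y)$, with $|p|:=\max(|x|,|y|)$. For the moment we treat these pairs as free
complex parameters, in the domain
\[
{\cal D}_n:=\Big\{(p_0,\ldots,p_n)\in(\C^2)^{n+1}:\
\max_k|p_k|<9,\ \sum_k|{\rm Im}\,y_k|<\tfrac12\Big\}.
\]
Given a point of ${\cal D}_n$ and $z_1,\ldots,z_n$ with $|z_k|<8$, start from the
trivial cell with rate $\bar\eps e^{x_0}$ and apply
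\[
R\big(\,\cdot\,;\ \bar\eps e^{x_k},\ e^{y_k}/(Nq),\ z_k\big)
\qquad\mbox{for }k=1,\ldots,n.
\]
Call the result $U[p_0,\ldots,p_n;z_1,\ldots,z_n]$, and omit the $z_k$ when all
of them equal $1$. We have $e^9\bar\eps\leq\eta^3$, and the total loss of angle
is less than $\frac12$. So Proposition~\ref{P:step} applies at each step, and all
these cells have size $e^9\bar\eps$ and angle $\frac12$.

Consider the cells with this size and angle whose rate is $\bar\eps e^x$ for some
$|x|<9$. An {\em observable} is a bounded function ${\cal O}$ of such cells that
is holomorphic in holomorphic families and does not change when a cell is
replaced by a subcell.

\begin{lemma}{\bf(Loss of memory)}\label{L:mem}
For each observable ${\cal O}$ there are holomorphic functions $g_j$ on
${\cal D}_j$ $(j\geq0)$ such that $|g_j|\leq2\cdot8^{-j}\sup|{\cal O}|$ and
\begin{equation}\label{gsum}
{\cal O}\big(U[p_0,\ldots,p_n]\big)=\sum_{j=0}^ng_j(p_{n-j},\ldots,p_n)
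\qquad\mbox{on }{\cal D}_n.
\end{equation}
\end{lemma}
{\bf Proof} Put $g_0(p_0):={\cal O}(U[p_0])$. For $j\geq1$, consider
\[
H(z_1,\ldots,z_j):={\cal O}\big(U[p_0,\ldots,p_j;z_1,\ldots,z_j]\big)
-{\cal O}\big(U[p_1,\ldots,p_j;z_2,\ldots,z_j]\big),
\]
and put $g_j(p_0,\ldots,p_j):=H(1,\ldots,1)$. Then (\ref{gsum}) is a telescoping
sum.

Suppose that $z_k=0$ for some $k$. In both constructions, the cell with
parameter $p_k$ then has the trivial cell $U[p_k]$ as a subcell. By
Proposition~\ref{P:step}~(iv), both final cells have the subcell
$U[p_k,\ldots,p_j;z_{k+1},\ldots,z_j]$, so $H=0$. Thus every monomial in the
power series of $H$ is divisible by $z_1\cdots z_j$. The function $z\mapsto
H(z,\ldots,z)$ is therefore holomorphic in $|z|<8$, is bounded by
$2\sup|{\cal O}|$, and vanishes to order at least $j$ at the origin. The Schwarz
lemma gives the stated bound at $z=1$.\qed

We apply this to the two components of
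\begin{equation}
\Phi=(\Phi^x,\Phi^y):=\Big(\log\frac{(N-1)!\,\la}{N\eps^N}-2\log\mu,\
-2\log\mu\Big).
\end{equation}
By Proposition~\ref{P:step}, they are observables and are $O(\eta)$. For the rest
of this section, $g_j$ denotes the resulting $\C^2$-valued functions and
$\Phi_n(p_0,\ldots,p_n)$ denotes the sum in (\ref{gsum}). The $g_j$ depend only
on $N$ and $q$, and they are real for real arguments.

Let $Q:=[-8,8]^2$. The open polydisc of radius $1/(2j+2)$ around any point of
$Q^{j+1}$ lies in ${\cal D}_j$. By Cauchy's estimates, with the supremum norm on
the arguments,
\begin{equation}\label{cauchy}
|g_j|+\|\nabla g_j\|+\|\nabla^2g_j\|\leq C\eta(j+1)^28^{-j}
\qquad\mbox{on }Q^{j+1}.
\end{equation}
The sum of the right-hand side over $j\geq i$ is at most $C\eta4^{-i}$.

For the flow (\ref{flow}), write $\eps_n=\bar\eps e^{x_n}$,
$\Theta_n=e^{y_{n+1}}/(Nq)$ and $y_0:=0$. As long as $p_0,\ldots,p_n\in Q$, level
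$n$ is regular and $U_n=U[p_0,\ldots,p_n]$. Since $\tilde\mu_n=\mu_n$, the flow
takes the form
\begin{equation}\label{prec}
p_{n+1}=(Nx_n+u_n,\ u_n)+\Phi_n(p_0,\ldots,p_n),\qquad
x_0=\log\frac{N\de}{\al_1\bar\eps}.
\end{equation}

\subsection{The fixed point}

\begin{proposition}{\bf(Hyperbolic fixed point)}\label{P:fix}
There are $p_*=(x_*,y_*)$ and $\La$, depending only on $N$ and $q$, with
\begin{equation}\label{fixval}
x_*=O(\eta),\qquad y_*=\frac{2\bar\eps}{N-1}\big(1+O(\eta)\big),\qquad
\La=N+O(\eta),
\end{equation}
such that for all rates satisfying (\ref{assum}) there is a $\de_*>0$ with the
following properties.\medskip

\noi{\bf(i)} For $\de=\de_*$, the solution $p_n^{\rm c}$ of (\ref{prec})
satisfies $|p_n^{\rm c}|\leq2$ for all $n$, and
$\sum_n|p_n^{\rm c}-p_*|<\infty$. Moreover, $m_ne^{ny_*/2}$ has a positive finite
limit.\medskip

\noi{\bf(ii)} For $0<|\log(\de/\de_*)|\leq6$, let $n(\de)$ be the first $n$ with
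$|x_n-x_n^{\rm c}|>6$. Then $p_n\in Q$ for $n<n(\de)$, and
\begin{equation}\label{exit}
\La^{-n(\de)}\asymp|\de-\de_*|,\qquad m_{n(\de)}\asymp e^{-n(\de)y_*/2}.
\end{equation}
One has $x_{n(\de)}<-4$ if $\de<\de_*$, and $x_{n(\de)}>4$ if $\de>\de_*$.
\end{proposition}
{\bf Proof} Put $\Phi_\infty(p):=\sum_{j\geq0}g_j(p,\ldots,p)$. By
(\ref{cauchy}), the map
\[
p\mapsto\big(-\Phi_\infty^x(p)/(N-1),\ \Phi_\infty^y(p)\big)
\]
is a contraction of $Q$. Its fixed point $p_*$ is $O(\eta)$ and solves
$p_*=(Nx_*,0)+\Phi_\infty(p_*)$. Thus $y_*$ is a limit of values of $-2\log\mu$
for cells with rate $\bar\eps e^{x_*}$ and size $e^9\bar\eps$, and (\ref{lamu})
gives the formula for $y_*$.

To prove (i), rewrite the recursion in (\ref{prec}) as
\begin{equation}\label{back}
x_n=N^{-1}(x_{n+1}-u_n-\Phi_n^x),\qquad y_{n+1}=u_n+\Phi_n^y,\qquad y_0=0.
\end{equation}
The right-hand sides define a map of the set of sequences in $[-2,2]^2$ into
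itself. Its Lipschitz constant in the supremum norm is at most $N^{-1}+C\eta<1$.
Let $(p_n^{\rm c})$ be its fixed point, and put
$\de_*:=\al_1\bar\eps e^{x_0^{\rm c}}/N$. Define
\[
\rho_n:=|x_n^{\rm c}-x_*|+|y_n^{\rm c}-y_*|,\qquad
\hat\rho_n:=4^{-n}+\sum_{k\leq n}4^{k-n}\rho_k.
\]
By (\ref{cauchy}),
$|\Phi_n(p_0^{\rm c},\ldots,p_n^{\rm c})-\Phi_\infty(p_*)|\leq C\eta\hat\rho_n$.
Subtract from (\ref{back}) the corresponding equations for $p_*$, and sum over
$n\leq l$. Since $(\rho_n)$ is bounded and $(u_n)$ is summable, we obtain
\[
\sum_{n\leq l}\rho_n\leq(N^{-1}+C\eta)\sum_{n\leq l}\rho_n+C'.
\]
So $(\rho_n)$ and $(\hat\rho_n)$ are summable. The claim about $m_n$ follows from
\begin{equation}\label{logm}
2\log m_n=\sum_{k<n}(u_k-y_{k+1}).
\end{equation}

To prove (ii), put $P_n:=p_n-p_n^{\rm c}$ and $\Delta_n:=x_n-x_n^{\rm c}$, with
$P_n:=0$ for $n<0$. Then $P_0=(\log(\de/\de_*),0)$. By induction, using
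(\ref{prec}) and (\ref{cauchy}), for $n<n(\de)$ we have $p_n\in Q$,
$\max_{k\leq n}|P_k|=|\Delta_n|$, and
\begin{equation}\label{cone}
P_{n+1}=(N\Delta_n,0)+O(\eta|\Delta_n|).
\end{equation}
So $\Delta_n$ keeps its sign and grows geometrically. It follows that
$n(\de)<\infty$ and $\sum_{n\leq n(\de)}|P_n|\leq C$. In view of (\ref{logm}) and
(i), this proves all of (ii) except the first relation in (\ref{exit}).

For that relation we linearize. Let $A_i$ be the $2\times2$ matrix obtained by
differentiating $g_j(p_{n-j},\ldots,p_n)$ with respect to $p_{n-i}$ at
$(p_*,\ldots,p_*)$ and summing over $j\geq i$. By (\ref{cauchy}),
$\|A_i\|\leq C\eta4^{-i}$, and for $n<n(\de)$,
\begin{equation}\label{lin}
P_{n+1}=(N\Delta_n,0)+\sum_{i\geq0}A_iP_{n-i}+E_n,\qquad
|E_n|\leq C\eta|\Delta_n|\big(|\Delta_n|+\hat\rho_n\big).
\end{equation}
We seek a number $\La$ and a row vector $\psi=(1,c)$ such that
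\begin{equation}\label{eig}
\La\psi=(N,0)+\psi A(\La),\qquad\mbox{where}\quad
A(\La):=\sum_{i\geq0}\La^{-i}A_i.
\end{equation}
The map
$(\La,c)\mapsto\big(N+(\psi A(\La))^x,\ (\psi A(\La))^y/\La\big)$ is a
contraction of $[N-\frac12,N+\frac12]\times[-1,1]$. So (\ref{eig}) has a solution
with $\La=N+O(\eta)$ and $c=O(\eta)$, depending only on $N$ and $q$. Define
\[
\Xi_n:=\psi P_n+\sum_{j\geq1}\psi_jP_{n-j},\qquad
\psi_j:=\psi\sum_{i\geq j}\La^{j-1-i}A_i.
\]
Then $\Xi_n=(1+O(\eta))\Delta_n$ for $n\leq n(\de)$. We have
$\psi A_j+\psi_{j+1}=\La\psi_j$ for $j\geq1$, and
$(N,0)+\psi A_0+\psi_1=\La\psi$ by (\ref{eig}). Hence (\ref{lin}) gives
\[
\Xi_{n+1}=\La\Xi_n+\psi E_n
=\La\Xi_n\Big(1+O\big(\eta(|\Delta_n|+\hat\rho_n)\big)\Big).
\]
Each relative error is $O(\eta)$, and their absolute values have sum at most
$C'$ over $n<n(\de)$. Therefore
$|\Delta_{n(\de)}|\asymp\La^{n(\de)}|\Delta_0|$. Since
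$6<|\Delta_{n(\de)}|\leq C$ and $|\Delta_0|\asymp|\de-\de_*|$, we are done.\qed

\section{Critical behavior}\label{S:crit}

\subsection{Survival bounds}

The next proposition shows that $m_n$ measures the probability that the process
on the infinite lattice survives up to the time scale of level $n$.

\begin{proposition}{\bf(Survival bounds)}\label{P:surv}
If level $n$ is regular, then
\begin{equation}
\theta_\de(1/\ka_n)\geq\tfrac12m_n\qquad\mbox{and}\qquad
\theta_\de(1/\ka_{n+1})\leq2m_n.
\end{equation}
\end{proposition}
The upper bound compares the rest of the lattice with a constant source of
infection. We first show that a cell exposed to such a source relaxes quickly.

\begin{lemma}{\bf(Cell with a source)}\label{L:source}
In a cell with size $\eta^3$, angle $1$ and $|\eps|\leq\eta^3$, every $v$ with
$\one v=1$ satisfies
\[
\|e^{s(G+3NI)}v-e_1\|_w\leq Cs^{-1/2}e^{-s/2}\|v-e_1\|+C\eta^3\qquad(s>0).
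\]
\end{lemma}
{\bf Proof} The matrix $A:=G+3NI$ maps into the kernel of $\one$. This kernel has
the basis consisting of $e_1-e_0$ and the $e_j$ with $j\in F$. By (\ref{C1}),
$A(e_1-e_0)=-3N(e_1-e_0)+O(\eta)$, so the corresponding column has
$\ell^1\leq-1$. By (\ref{C2}), the fast columns have
$\ell^1_j\leq-w_j^2/\eta+3Nw_j\leq-w_j^2$. Hence (\ref{smooth}) holds for $A$ on
the kernel, with $c=1$. Now use $\|Ae_1\|\leq C\eta^3$ and
\[
e^{sA}v-e_1=e^{sA}(v-e_1)+\int_0^se^{tA}Ae_1\,dt.
\]
\qed

\noi
{\bf Proof of Proposition~\ref{P:surv}} Let $V_t(A)$ be the probability that the
process on $\Omega_N$, started from the finite set $A$, is extinct at time $t$.
The Harris inequality gives
\begin{equation}\label{harris}
V_t(A\cup A')\geq V_t(A)V_t(A').
\end{equation}
By (\ref{assum}), the total rate at which a site of $\Omega^k$ infects sites
outside $\Omega^k$ is
\begin{equation}\label{out}
(1-N^{-1})\sum_{l>k}\al_l\leq\al_{k+1}.
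\end{equation}
Apply (\ref{harris}) to these infections in the backward equation. Viewing $V_t$
as a function on the subsets of $\Omega^k$, we obtain
\begin{equation}\label{Vineq}
\tfrac{\partial}{\partial t}V_t\geq
\big(\sG_k^\top-\al_{k+1}\theta_\de(t)N^k\sM_k\big)V_t.
\end{equation}

Let $s_0$ be a large constant depending only on $N$, and put
$t_k:=s_0\sum_{l=1}^k\ka_l^{-1}$. For $k\leq n$ we construct probability laws
$v^k$ on the subsets of $\Omega^k$ such that
\begin{equation}\label{ind}
V_{t_k}\geq\sB v^k\quad\mbox{on the subsets of }\Omega^k,\qquad
\|v^k-e_1\|_w\leq\tfrac1{10},
\end{equation}
where the norm refers to the cell $U_k$. Averaging the first inequality over
singletons shows that (\ref{ind}) implies
\begin{equation}\label{thk}
\theta_\de(t_k)\leq m_k\one Mv^k\leq2m_k.
\end{equation}
For $k=0$ we take $v^0:=e_1$. Assume that $v^{k-1}$ has been constructed. By
(\ref{harris}) and translation invariance,
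$V_{t_{k-1}}\geq\sB(v^{k-1})^{\otimes N}$ on the subsets of $\Omega^k$. For
$t\geq t_{k-1}$ we have $\theta_\de(t)\leq2m_{k-1}\leq3m_k$. Put
$c:=3\al_{k+1}m_kN^k$. Then (\ref{Vineq}) gives
$\frac\partial{\partial t}V_t\geq(\sG_k^\top-c\sM_k)V_t$ for these $t$. By
(\ref{selfdual}) and Lemma~\ref{L:exact},
\[
(\sG_k^\top-c\sM_k)\sB=\sB(\sG_k+c\sI_k),\qquad\sG_k+c\sI_k=\ka_k(G+3NI).
\]
The matrix $\sG_k^\top-c\sM_k$ has nonnegative off-diagonal entries, so its
semigroup preserves order. Hence the first part of (\ref{ind}) holds for
\[
v^k:=e^{s_0(G+3NI)}(v^{k-1})^{\otimes N}.
\]
This is a probability law, since $\sG_k+c\sI_k$ is the transpose of a Markov
generator. By Proposition~\ref{P:step}~(i), $(v^{k-1})^{\otimes N}$ has norm at
most $C$ in the coordinates of $U_k$. So Lemma~\ref{L:source} gives the second
part of (\ref{ind}), provided $s_0$ is large enough.

For small $q$ we have $t_n\leq2s_0/\ka_n\leq1/\ka_{n+1}$, so (\ref{thk}) proves
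the upper bound. For the lower bound, recall that by duality $\theta_\de(t)$ is
the density at time $t$ of the process started with all sites infected. This is
at least the mean density of $X^{(n)}$ started from the law $v^n$. By
(\ref{semi}) and (\ref{ind}),
\[
\theta_\de(1/\ka_n)\geq m_n\one Me^Gv^n
\geq m_n\big(\tfrac9{10}-C\eta^{1/2}\big)\geq\tfrac12m_n.
\]
\qed

\subsection{The first moment}

\begin{lemma}{\bf(First moment bounds)}\label{L:mom}
If $U_n$ is defined, then
\begin{equation}\label{Kn}
K_n(s):=\frac{\tau_n(s/\ka_n)}{N^nm_n^2}
=\big(1+O(\eta)\big)e^{-\eps_ns}+O\big(\eta^{1/2}s^{-1/2}e^{-s/2}\big)
\qquad(s>0).
\end{equation}
For all $\de$ and $n$,
\begin{equation}\label{renew}
\tau_n(t)\leq\tau_\de(t)\leq\tau_n(t)
+\al_{n+1}\int_0^t\tau_n(s)\tau_\de(t-s)\,ds.
\end{equation}
\end{lemma}
{\bf Proof} The measure $\sI_n[\emptyset]+[\emptyset]$ is the law of a uniformly
chosen singleton. By symmetry and Lemma~\ref{L:exact},
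$K_n(s)=\one Me^{sG}Ie_0$. Now (\ref{Kn}) follows from (\ref{semi}) and
(\ref{C1}).

The first inequality in (\ref{renew}) is monotonicity. For the second, note that
an infection path either stays in $\Omega^n$ or has a first arrow leaving
$\Omega^n$. By (\ref{out}), such arrows occur at time $s$ with intensity at most
$\al_{n+1}\tau_n(s)$. The endpoint of each is connected, on average, to
$\tau_\de(t-s)$ sites at time $t$.\qed

Since $N^nm_n^2/\ka_n=N/\al_{n+1}$, for all $c\geq0$ we have
\begin{equation}\label{lap}
\al_{n+1}\int_0^\infty e^{c\ka_nt}\tau_n(t)\,dt=N\int_0^\infty e^{cs}K_n(s)\,ds.
\end{equation}
Also, $\tau_n(t)$ lies between $\P[X^{(n)}_t\neq\emptyset]$ and $N^n$ times this
probability. So (\ref{Kn}) shows that
\begin{equation}\label{chin}
\chi_n\asymp q^{-n}/\eps_n\quad\mbox{and}\quad T_n=1/(\ka_n\eps_n)
\qquad\mbox{if }0<\eps_n\leq\eta^3.
\end{equation}

\subsection{The critical exponents}

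{\bf Proof of Theorem~\ref{T:main}} Define the exponents by
\begin{equation}\label{expdef}
\La^\beta=e^{y_*/2},\qquad\La^\gamma=q^{-1},\qquad\La^{\np}=N^{1/d},\qquad
\La^{\nl}=\frac{e^{y_*}}{Nq}.
\end{equation}
Part~(d) follows from (\ref{expdef}), $q=N^{-2/d}$ and (\ref{fixval}). By
(\ref{assum}), $\al_nq^{-n}$ has a positive finite limit. So by (\ref{mk}),
$m_n\asymp\La^{-n\beta}$ implies $\ka_n\asymp\La^{-n\nl}$.

We prove (a)--(c) with $\de_*$ in place of $\dc$. Then (a) gives survival just
below $\de_*$ and (b) gives extinction just above it, so that $\dc=\de_*$. We
will use the following consequence of (\ref{lamu}) and (\ref{flow}). If level $k$
is regular, $U_k$ has size $\si\leq\eta^3$, and $|\eps_k|\leq\si$, then
\begin{equation}\label{crude}
|\eps_{k+1}|\leq3\si(\si/\bar\eps)^{N-1},\qquad\mbox{and}\qquad
\eps_{k+1}\geq\tfrac13\si(\si/\bar\eps)^{N-1}\quad\mbox{if }\eps_k=\si.
\end{equation}
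Note also that $U_{n(\de)}$ has size $\eta e^9\bar\eps\leq e^{-4}\bar\eps$.\medskip

\noi{\em Part (a).} Let $e^{-6}\de_*\leq\de<\de_*$ and $n=n(\de)$. Put
$\si_k:=2^{n-k}e^{-4}\bar\eps$ for $k\geq n$. By Proposition~\ref{P:fix},
$|\eps_n|\leq\si_n$. By induction, using (\ref{crude}) and
Proposition~\ref{P:step}~(iii), $U_k$ has size $\si_k$ and $|\eps_k|\leq\si_k$
for all $k\geq n$. So all levels are regular, and $\mu_k=1+O(\si_k)$. Therefore
$m_k$ converges to a limit $m_\infty\asymp m_n$, while $\ka_k\to0$.
Proposition~\ref{P:surv} and (\ref{exit}) give
\[
\theta_\de(\infty)\asymp m_\infty\asymp\La^{-n(\de)\beta}\asymp(\de_*-\de)^\beta.
\]

\noi{\em Part (c).} Let $\de=\de_*$. By Proposition~\ref{P:fix}, all levels are
regular, and
\[
\eps_n\asymp1,\qquad m_n\asymp\La^{-n\beta},\qquad\ka_n\asymp\La^{-n\nl}.
\]
The claim about $T_n$ follows from (\ref{chin}). Let $n\geq1$ and
$1/\ka_n\leq t\leq1/\ka_{n+1}$, so that $t\asymp\La^{n\nl}$. By
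Proposition~\ref{P:surv}, $\frac12m_{n+1}\leq\theta_\de(t)\leq2m_{n-1}$. This
proves the claim about $\theta_{\de}$.

Put $K(s):=\tau_\de(s/\ka_n)/(N^nm_n^2)$. Then (\ref{renew}) reads
$K_n\leq K\leq K_n+NK_n*K$, where $*$ denotes convolution. By (\ref{Kn}),
$K_n(s)\leq Cs^{-1/2}e^s$. Since $K$ is locally bounded, we may iterate the upper
bound, and obtain
\[
K(s)\leq\sum_{l\geq1}N^{l-1}K_n^{*l}(s)\leq
e^s\sum_{l\geq1}\frac{C^ls^{l/2-1}}{\Gamma(l/2)}.
\]
On the other hand, $K(s)\geq K_n(s)\geq\frac12e^{-\eps_ns}$ for $s\geq1$. Thus
$K(s)\asymp1$ for $1\leq s\leq\ka_n/\ka_{n+1}$, uniformly in $n$. Consequently
\[
\tau_\de(t)\asymp N^nm_n^2\asymp\La^{n(d\np-2\beta)}\asymp t^{(d\np-2\beta)/\nl}.
\]

\noi{\em Part (b).} Let $\de_*<\de\leq e^6\de_*$. Then
$\eps_{n(\de)}>e^4\bar\eps$. By (\ref{crude}) with $\si=\eps_k$, from level
$n(\de)$ on the rate at least doubles at each regular level. So the first level
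$n'(\de)$ at which the rate is at least $\eta^3$ satisfies
$n(\de)\leq n'(\de)\leq n(\de)+C'$. For large $n$, put
\[
\de_n:=\inf\{\de\in(\de_*,e^6\de_*]:n'(\de)\leq n\}.
\]
This sequence is nonincreasing, and $\de_n-\de_*\asymp\La^{-n}$ by (\ref{exit}).

The rates are continuous in $\de$ where they are defined. Approaching $\de_n$
from the left shows that level $n$ is regular at $\de_n$. Approaching it from the
right shows that $\eps_k=\eta^3$ for some $k\leq n$. By the doubling property,
$k=n$. Hence, at $\de=\de_n$, (\ref{crude}) gives
\[
\eps_n=\eta^3,\qquad
\eps_{n+1}\geq\frac{\eta^{3N}}{3\,(N-1)!\,q}\geq\eta^{-1}.
\]
Since $n-n(\de_n)$ is bounded, (\ref{exit}) gives
$\ka_n\asymp\ka_{n+1}\asymp\La^{-n\nl}$ at $\de=\de_n$. From (\ref{chin}) and
$\tau_\de\geq\tau_n$ we get
\[
\chi(\de_n)\geq q^{-n}/C'\qquad\mbox{and}\qquad r(\de_n)\geq-\eta^3\ka_n.
\]
For the converse bounds we go up one level. By (\ref{Kn}) and (\ref{lap}),
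\[
\al_{n+2}\int_0^\infty e^{\ka_{n+1}t/4}\tau_{n+1}(t)\,dt\leq C\eta^{1/2}
\leq\tfrac12.
\]
Multiply (\ref{renew}) at level $n+1$ by $e^{\ka_{n+1}t/4}$, integrate over a
finite time interval, and let the interval grow. This yields
\[
\int_0^\infty e^{\ka_{n+1}t/4}\tau_{\de_n}(t)\,dt\leq1/\al_{n+2}.
\]
So $\chi(\de_n)\leq C'q^{-n}$ and $r(\de_n)\leq-\ka_{n+1}/4$. We have shown that
$\chi(\de_n)\asymp\La^{n\gamma}$ and $-r(\de_n)\asymp\La^{-n\nl}$. Both $\chi$ and
$r$ are monotone in $\de$, so the claims about them follow.

Finally, (\ref{chin}) gives $\chi_k(\de)\leq\chi_k(\de_*)\asymp q^{-k}=L_k^2$ for
all $k$. Integrating (\ref{renew}) gives
$\chi_k(\de)\geq\chi(\de)/(1+\al_{k+1}\chi(\de))$, which is at least
$\frac12\chi(\de)$ once $\al_{k+1}\chi(\de)\leq1$. Together these bounds show
that $\xi(\de)^2\asymp\chi(\de)$. Since $\gamma=2\np$, the proof is
complete.\qed

\subsection{The scaling limit}

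{\bf Proof of Theorem~\ref{T:lim}} Take $m_n$ and $\ka_n$ from (\ref{mk}). Their
asymptotics follow from Proposition~\ref{P:fix}~(i) and (\ref{expdef}). By the
Markov property and Lemma~\ref{L:exact}, the expression under the limit in
(\ref{Wk}) equals ${\cal O}(U_n)$, where
\[
{\cal O}(U):=\one Me^{(s_k-s_{k-1})G}\cdots Me^{(s_2-s_1)G}Me^{s_1G}Ie_0.
\]
This function is holomorphic in the entries of $U$ and is unchanged on passing to
a subcell. By (\ref{semi}) it is bounded, so it is an observable. Let $g_j$ now
be the functions that Lemma~\ref{L:mem} associates with it. Since
$U_n=U[p_0^{\rm c},\ldots,p_n^{\rm c}]$ and $p_n^{\rm c}\to p_*$, dominated
convergence gives
\[
{\cal O}(U_n)=\sum_{j=0}^ng_j(p_{n-j}^{\rm c},\ldots,p_n^{\rm c})
\ \longrightarrow\ \sum_{j\geq0}g_j(p_*,\ldots,p_*).
\]
The limit depends only on $N$, $q$ and $s_1,\ldots,s_k$.

For positivity, note that $Me^Gv=v_1e_1+O(\eta^{1/2}\|v\|)$ in $U_n$, by
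(\ref{semi}). So $Me^G$ preserves the cone of real vectors with $\|v\|\leq3v_1$.
On this cone, both $(Me^Gv)_1$ and $\one Me^Gv$ are at least $v_1/2$. The vector
$Ie_0$ lies in the cone and has $(Ie_0)_1\geq\frac12$. Hence
$W_k(1,\ldots,k)\geq2^{-k-1}$.\qed

\subsection{Discussion}

Three questions remain open.

$1^\circ$ Do the exponents exist for all $d<4$? Lemma~\ref{L:mem} requires only
a priori bounds that tolerate complex parameters, together with the subcell
property. Our a priori bounds, however, rely on a wide gap between slow and fast
modes.

$2^\circ$ Can the condition $\sup_n|u_n|\leq1$ in (\ref{assum}) be dropped? One
would have to show that every critical trajectory eventually enters the domain of
Proposition~\ref{P:step}.

$3^\circ$ The question in \cite[Section~3.3]{AS10}, taken literally, asks for an
exact transformation that maps contact processes to contact processes. Ours
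leaves that class after one step, and we do not know whether this can be avoided.

\begin{thebibliography}{JOWH99}

\bibitem[AJ07]{AJ07}
M.~Aizenman and P.~Jung. On the critical behavior at the lower phase transition
of the contact process. {\em ALEA} 3 (2007), 301--320.

\bibitem[ABMT26]{ABMT26}
C.~Alves, R.~Baldasso, C.G.~Moreira and A.~Teixeira. Percolation on hierarchical
lattices. arXiv:2606.11503.

\bibitem[AS10]{AS10}
S.R.~Athreya and J.M.~Swart. Survival of contact processes on the hierarchical
group. {\em Probab.\ Theory Related Fields} 147 (2010), 529--563.

\bibitem[BFS98]{BFS98}
V.~Bach, J.~Fr\"ohlich and I.M.~Sigal. Renormalization group analysis of spectral
problems in quantum field theory. {\em Adv.\ Math.} 137 (1998), 205--298.

\bibitem[BG90]{BG90}
C.~Bezuidenhout and G.~Grimmett. The critical contact process dies out.
{\em Ann.\ Probab.} 18 (1990), 1462--1482.

\bibitem[BS75]{BS75}
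P.M.~Bleher and Ya.G.~Sinai. Critical indices for Dyson's
asymptotically-hierarchical models. {\em Comm.\ Math.\ Phys.} 45 (1975),
247--278.

\bibitem[CS08]{CS08}
L.-C.~Chen and A.~Sakai. Critical behavior and the limit distribution for
long-range oriented percolation.~I. {\em Probab.\ Theory Related Fields} 142
(2008), 151--188.

\bibitem[GJ87]{GJ87}
J.~Glimm and A.~Jaffe. {\em Quantum Physics: A Functional Integral Point of
View}, 2nd ed. Springer, 1987.

\bibitem[HH99]{HH99}
H.~Hinrichsen and M.~Howard. A model for anomalous directed percolation.
{\em Eur.\ Phys.\ J.~B} 7 (1999), 635--643.

\bibitem[HS04]{HS04}
R.~van der Hofstad and A.~Sakai. Gaussian scaling for the critical spread-out
contact process above the upper critical dimension. {\em Electron.\ J.\ Probab.}
9 (2004), 710--769.

\bibitem[HV01]{HV01}
J.~Hooyberghs and C.~Vanderzande. One-dimensional contact process: duality and
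renormalization. {\em Phys.\ Rev.~E} 63 (2001), 041109.

\bibitem[Hut21]{Hut21}
T.~Hutchcroft. The critical two-point function for long-range percolation on the
hierarchical lattice. arXiv:2103.17013.

\bibitem[Hut22]{Hut22}
T.~Hutchcroft. Critical cluster volumes in hierarchical percolation.
arXiv:2211.05686.

\bibitem[JOWH99]{JOWH99}
H.K.~Janssen, K.~Oerding, F.~van Wijland and H.J.~Hilhorst. L\'evy-flight
spreading of epidemic processes leading to percolating clusters.
{\em Eur.\ Phys.\ J.~B} 7 (1999), 137--145.

\bibitem[KR22]{KR22}
T.~Kennedy and S.~Rychkov. Tensor RG approach to high-temperature fixed point.
{\em J.\ Stat.\ Phys.} 187 (2022), article 33.

\bibitem[Lig99]{Lig99}
T.M.~Liggett. {\em Stochastic Interacting Systems: Contact, Voter and Exclusion
Processes}. Springer, 1999.

\bibitem[Mon15]{Mon15}
C.~Monthus. Dyson hierarchical quantum ferromagnetic Ising chain with pure or
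random transverse fields. arXiv:1503.03727.

\bibitem[Sak01]{Sak01}
A.~Sakai. Mean-field critical behavior for the contact process.
{\em J.\ Stat.\ Phys.} 104 (2001), 111--143.

\bibitem[Sak02]{Sak02}
A.~Sakai. Hyperscaling inequalities for the contact process and oriented
percolation. {\em J.\ Stat.\ Phys.} 106 (2002), 201--211.

\bibitem[Swa09]{Swa09}
J.M.~Swart. The contact process seen from a typical infected site.
{\em J.\ Theoret.\ Probab.} 22 (2009), 711--740.

\end{thebibliography}

\end{document}
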